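# The inverse problem for Ruelle resonances of Anosov diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which spectra occur as Ruelle resonances of smooth Anosov diffeomorphisms. Every conjugation-invariant subset of the punctured unit disc that accumulates at most at 0 occurs, with arbitrary multiplicities and Jordan blocks. It can be realised by an area-preserving $C^\infty$ Anosov diffeomorphism of $\mathbb T^2$ in any hyperbolic homotopy class. In every dimension, the whole spectrum below an explicit threshold can be prescribed by a $C^r$-small perturbation near one fixed point. It follows that maps with finitely many resonances are dense, that generic maps have simple resonances obeying no counting bound, and that the global trace formula conjectured for $C^\infty$ Anosov flows is false.

## 1. Introduction

Let $M$ be a closed connected $d$-manifold with a smooth probability measure $\mathrm{vol}$. All maps are $C^\infty$. Put $\langle f,g\rangle=\int fg\,d\mathrm{vol}$, and define the transfer operator of a diffeomorphism $F$ by $\langle L_Ff,g\rangle=\langle f,g\circ F\rangle$.

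If $F$ is a transitive Anosov diffeomorphism, then $(I-zL_F)^{-1}:C^\infty\to\mathcal D'$ extends meromorphically to $\mathbb C$ [GL, FRS]. The inverses of its poles are the *Ruelle resonances*. They are eigenvalues of $L_F$ on anisotropic spaces, and a Jordan block of size $k$ at $\lambda$ contributes a term $n^{k-1}\lambda^n$ to the correlations $\langle f,g\circ F^n\rangle$. The resonance $1$ is simple, and all others satisfy $0<|\lambda|<1$.

A *spectrum* $\Sigma$ assigns to each $\lambda$ with $0<|\lambda|<1$ a finite, possibly empty, non-increasing list $\Sigma(\lambda)$ of positive integers. It is *admissible* if $\Sigma(\bar\lambda)=\Sigma(\lambda)$ and, for each $\tau>0$, only finitely many $\lambda$ with $|\lambda|\ge\tau$ have a non-empty list. The sizes of the Jordan blocks of $L_F$ define an admissible spectrum $\mathrm{Sp}(F)$. We ask which admissible spectra arise in this way.

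### Previous results

Linear toral automorphisms have no resonance except $1$. Adam [A] showed that their generic analytic perturbations on $\mathbb T^2$ have at least one more. Slipantschuk, Bandtlow and Just [SBJ1, SBJ2] and Pollicott and Sewell [PS] computed the spectra of families of rational maps of $\mathbb T^2$. Each of these spectra is generated multiplicatively by finitely many numbers.

Let $N_F(\tau)$ count the resonances of modulus greater than $\tau$. Jézéquel [J3] proved that $N_F(\tau)=O(|\log\tau|^d)$ for analytic maps, and that the exponent is attained by a dense set of analytic maps of $\mathbb T^2$. In [J1] he constructed $C^\infty$ *weighted horseshoes* with arbitrarily many resonances and with failing trace formulae. He noted there that these examples are not Anosov and do not have the natural weight. In [J4] he proved that generic *expanding* maps have simple resonances, and pointed to the corresponding question for Anosov systems.

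### New results

**Theorem A.** *Let $\Sigma$ be an admissible spectrum and let $\mathsf A\in GL_2(\mathbb Z)$ be hyperbolic. There is an area-preserving $C^\infty$ Anosov diffeomorphism $G$ of $\mathbb T^2$, homotopic to $\mathsf A$, with $\mathrm{Sp}(G)=\Sigma$.*

The equality is exact: apart from $1$, the map has no other resonances. The counting bounds of [J1, J3] show that the theorem fails in the analytic and Gevrey classes.

Theorem A comes from a local result valid in all dimensions. Let $\mathscr A$ be either the set of all transitive Anosov diffeomorphisms of $M$ having a fixed point (the *general case*), or its subset of volume-preserving maps (the *conservative case*). On tori and nilmanifolds, transitivity and the existence of a fixed point are automatic.

For a fixed point $p$ of $F$, let $J=|\det DF|_{E^u_p}|$. Let $\mu_-$ and $\mu_+$ be the least and greatest values of $\max(|\mu|,|\mu|^{-1})$ over the eigenvalues $\mu$ of $D_pF$. For integers $r\ge1$ put
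$$\tau_r=J^{-1}\mu_-^{1/2}\mu_+^{-r/2}.$$
For an area-preserving surface map, $\tau_r=J^{-(r+1)/2}$.

**Theorem B.** *Let $F\in\mathscr A$ fix $p$, and let $r\ge1$. Let $\Sigma$ be any admissible spectrum that agrees with $\mathrm{Sp}(F)$ on $\{|\lambda|\ge\tau_r\}$. Then there are maps $G\in\mathscr A$, arbitrarily $C^r$-close to $F$ and equal to $F$ outside an arbitrarily small neighbourhood of $p$, such that $\mathrm{Sp}(G)=\Sigma$.*

**Corollary C.** *Give $\mathscr A$ the $C^\infty$ topology.*

1. *Maps with only finitely many resonances are dense.*
2. *For every function $N_0:(0,1)\to[1,\infty)$, a generic $F$ satisfies $\limsup_{\tau\to0}N_F(\tau)/N_0(\tau)=\infty$. In particular, it has infinitely many resonances.*
3. *All resonances of a generic $F$ are simple.*

For an Anosov flow with generator $X$, the global trace formula is the identity
$$\sum_{\mu\in\mathrm{Res}(-iX)}e^{-i\mu t}=\sum_\gamma\frac{T_\gamma^\#\,\delta(t-T_\gamma)}{|\det(I-\mathcal P_\gamma)|}\qquad\text{in }\mathcal D'(0,\infty).\tag{1}$$
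Here $\gamma$ runs over closed orbits, with period $T_\gamma$, primitive period $T^\#_\gamma$ and linearised Poincaré map $\mathcal P_\gamma$. Its validity for all $C^\infty$ Anosov flows is the conjecture of Dyatlov and Zworski [DZ], as formulated in [J1]. Jézéquel suggested that it might fail [J1], and proved it for a class containing all Gevrey flows [J2].

**Corollary D.** *Formula (1) fails for some volume-preserving $C^\infty$ Anosov flow on a closed 3-manifold.*

Our example is a suspension with constant roof. We make no claim about mixing flows.

### Method

We perturb $F$ separately on the orbits that spend exactly $j$ steps near $p$, for all large $j$. An exact algebraic identity converts this perturbation into an arbitrary polynomial finite-rank perturbation of $I-zL_F$, plus an error. If the polynomial is bounded on one disc, the error is small on a *larger* disc. A fixed point argument then prescribes the spectrum on the larger disc, and we iterate.

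The use of long passages near a fixed point is inspired by the renewal-type examples in [J1] and by operator renewal theory [Sa]. We also use pole placement from control theory [So], and a support argument related to [W]. The starting maps for Theorem A are those of [PS, SBJ2].

## 2. Background

We call an operator or a holomorphic function *real* if it commutes with complex conjugation. Write $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$ and $\mathbb D_R=\{|z|\le R\}$. We use three known facts about a transitive Anosov diffeomorphism $F$.

**(F1) Anisotropic spaces** [FRS, Lemma 2, §3.2, Theorem 1]. For $s>0$ there is a Hilbert space $C^\infty\subset\mathcal B\subset\mathcal D'$ on which $L_F$ is bounded, with essential spectral radius tending to $0$ as $s\to\infty$. It is a Sobolev space of variable order in $[-s,s]$. The order equals $s$ near the annihilator of $E^s$ and $-s$ near the annihilator of $E^u$. The dual $\mathcal B'$ has the opposite order. Both spaces contain $C^\infty$ densely and are stable under multiplication by smooth functions. We take the order function even, so that both are stable under conjugation.

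Concretely, take a chart $(x,y)$ centred at any point, whose axes are tangent there to $E^u$ and $E^s$ respectively. Let $\zeta=(\xi,\eta)$ be the dual variables. There are $\gamma>0$ and a cutoff $\chi$, equal to $1$ near the centre, such that
$$\|w\,\widehat{\chi f}\|_{L^2}\le C\|f\|_{\mathcal B},\qquad\|w'\,\widehat{\chi g}\|_{L^2}\le C\|g\|_{\mathcal B'}.\tag{2}$$
Here $w=\langle\zeta\rangle^s$ on $\mathcal C=\{|\eta|\le\gamma|\xi|\}$ and $w=\langle\zeta\rangle^{-s}$ elsewhere. The weight $w'$ is defined in the same way using $\mathcal C'=\{|\xi|\le\gamma|\eta|\}$.

**(F2) Stability** [GL, §2]. There is a $C^1$-neighbourhood $\mathcal U$ of $F$ such that, for each $\tau>0$, some integer $r(\tau)$ has the following property. On the smooth maps in $\mathcal U$, the resonances of modulus greater than $\tau$, counted with multiplicity, vary continuously in the $C^{r(\tau)}$ topology. So do the spectral projectors of isolated groups of these resonances, as operators from $C^\infty$ to distributions of order $r(\tau)$.

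In particular, among maps having $\lambda$ as a resonance of a given multiplicity, with $|\lambda|>\tau$, the ranks of $(L_G-\lambda)^i\Pi^G_\lambda$ are lower semicontinuous in that topology. Here $\Pi^G_\lambda$ is the spectral projector. These ranks determine the Jordan blocks.

**(F3) Foliations** (see [KH, LMM]). Stable leaves are dense. Local stable plaques are smooth and vary continuously in the $C^\infty$ topology. In a foliation box, volume disintegrates along the plaques with densities that are uniformly bounded in every $C^m$ norm. The same holds for unstable leaves.

If the leaves are one-dimensional, each half-leaf is also dense, since its limit set is a non-empty closed union of leaves.

**Lemma 1.** *Let $s>d$ be an integer.*

(a) *Restriction to stable plaques extends continuously from $C^\infty$ to $\mathcal B$, with values in distributions on the plaque. It is local, compatible with the action of $L_F$, and continuous with respect to the plaque.*

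(b) *If $f\in\mathcal B$ restricts to zero on a dense set of plaques in a foliation box, then $f=0$ in that box.*

(c) *In a chart as above, if $b$ is smooth and supported where $\chi=1$, then $x\mapsto\int f(x,y)b(x,y)\,dy$ is of class $C^{s-d}$. No nonzero $f\in\mathcal B$ is supported at a point.*

*Parts (a) and (b) also hold for $\mathcal B'$, unstable plaques and composition with $F$.*

*Proof.* Near the centre of a chart, stable plaques are graphs $x=\sigma(y)$ with $\|D\sigma\|\le\gamma/2$. For a test function $b$, the integral $\int e^{i(\xi\cdot\sigma(y)+\eta\cdot y)}b(y)\,dy$ is bounded on $\mathcal C$. Outside $\mathcal C$ it decreases rapidly, by integration by parts. Fourier inversion and (2) give the extension, and dominated convergence gives continuity in the plaque. Compatibility with cutoffs and with $L_F$ follows by density. This proves (a).

The disintegration formula in (F3) extends by density to $f\in\mathcal B$. Together with (a), this gives (b).

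For (c), the Fourier transform of the stated function is $\widehat{bf}(\xi,0)$. By (2) and the rapid decrease of $\int e^{i\eta\cdot y}b(x,y)\,dy$ in $\eta$, we may differentiate its Fourier representation $s-d$ times in $x$. Finally, a distribution supported at a point has polynomial Fourier transform, and a nonzero polynomial is not in $L^2(\mathcal C)$. ∎

**Pole types.** Let $\mathcal R(z)$ be a meromorphic family of operators with finite-rank principal part at $z_0$. The principal parts at $z_0$ of $\mathcal R(z)h(z)$, as $h$ ranges over vector-valued polynomials, form a finite-dimensional space. Multiplication by $z-z_0$ acts nilpotently on it. We call the list of its Jordan block sizes the *pole type* of $\mathcal R$ at $z_0$.

The pole type is unchanged by multiplying $\mathcal R$ on either side by a holomorphically invertible family. It is also unchanged by adding an identity block, restricting to a dense subspace, or enlarging the target space.

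For $(I-zL)^{-1}$, the pole type is the list of Jordan block sizes of $L$ at $1/z_0$. Indeed, taking principal parts identifies the generalised eigenspace with the space above, and identifies $L^{-1}$ with multiplication by $z$. For $\mathrm{diag}(\pi_1,\dots,\pi_k)^{-1}$, with scalar functions $\pi_i$, the pole type is the list of positive orders of vanishing of the $\pi_i$.

## 3. The inductive step and the local geometry

Sections 3–6 prove the following statement.

**Proposition 2.** *Let $F\in\mathscr A$ fix $p$, let $r\ge1$, and suppose that*
$$1/\tau_r<\rho<R<\rho\min(\mu_-,\rho/J).$$
*Let $\Sigma$ be admissible and agree with $\mathrm{Sp}(F)$ on $\{|\lambda|\ge1/\rho\}$.*

(i) *There are maps $G\in\mathscr A$, arbitrarily $C^r$-close to $F$, with $\mathrm{Sp}(G)=\Sigma$ on $\{|\lambda|\ge1/R\}$. They can be taken equal to $F$ near $p$ and outside any prescribed neighbourhood of $p$.*

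(ii) *There are maps $G\in\mathscr A$, arbitrarily $C^r$-close to $F$, whose resonances of modulus at least $1/R$ are all simple.*

### Constants

Choose $R'>R$, $\theta\in(1/\mu_-,1)$, $\Theta>\mu_+$ and $J<J_0<J_1$ such that
$$J_1\theta^{1/2}\Theta^{r/2}<\rho,\qquad \vartheta:=\max(\theta/\rho,\ J_1/\rho^2)<1/R'.\tag{3}$$
Since $\theta\Theta>1$, we have $J_1<\rho$. Write $L=L_F$ and $\Gamma=\|L\|_{L^2\to L^2}$. Fix an integer $s>d+2$ so large that the essential spectral radius of $L$ on $\mathcal B$ is less than $1/R'$, and
$$\Gamma\theta^s\le\vartheta,\qquad R'\theta^{s-d}<1.\tag{4}$$
Let $\mathcal H=\{f\in\mathcal B:\langle f,1\rangle=0\}$. This is the $L$-invariant complement of the eigenspace for the eigenvalue $1$.

Take a chart $(x,y)$ at $p$ whose axes are the local unstable and stable manifolds. Write $D_pF=F_u\oplus F_s$. Choose Euclidean norms with $\|F_u^{-1}\|,\|F_s\|<\theta$ and $\|F_u\|,\|F_s^{-1}\|<\Theta$.

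Let $\mathbb B=\{|x|\le\delta,\ |y|\le\delta\}$. We take $\delta$ so small that $\chi=1$ near $\mathbb B$, the sets $F^{\pm1}\mathbb B$ lie in the chart, and the next lemma holds. Let $W^u$ and $W^s$ be the intersections of $\mathbb B$ with the two axes. The lemma describes the classical Shilnikov coordinates.

**Lemma 3.** *For $(X,Y)\in\mathbb B$ and $j\ge1$ there is a unique orbit segment $\psi_{j,i}(X,Y)=(x_i,y_i)$, $0\le i\le j$, in $\mathbb B$ with $x_j=X$ and $y_0=Y$. It satisfies $|x_i|\le|X|$ and $|y_i|\le|Y|$. Each $\psi_{j,i}$ is a smooth embedding. Write $\psi_{j,0}^*\mathrm{vol}=\omega_j\,dX\,dY$. Then, for all $m\ge1$,*
$$\|x_i\|_{C^m}\le C_m\theta^{j-i},\qquad\|y_i\|_{C^m}\le C_m\theta^i,\qquad\|D^m\psi_{j,i}^{-1}\|\le C_m\Theta^{m\max(i,j-i)},$$
$$\|1/\omega_j\|_{C^m}\le C_mJ_0^j,\qquad\|\log\omega_j\|_{C^m}\le C_mj.$$

*Proof.* The axes are invariant, so for points of $\mathbb B$ the relation $(x',y')=F(x,y)$ is equivalent to
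$$x=P(x',y)\,x',\qquad y'=Q(x',y)\,y.$$
Here $P$ and $Q$ are smooth matrices close to $F_u^{-1}$ and $F_s$, with norms at most some $\theta_0<\theta$.

For small $\delta$, the resulting equations for the segment form a fixed point problem for a uniform contraction in the supremum norm over $i$. The derivatives of this contraction, of every order, are bounded independently of $j$. So the solution is unique and bounded in every $C^m$, uniformly in $i$ and $j$.

Now $x_i$ is a product of $j-i$ matrices $P$, applied to $X$. Leibniz's rule bounds its $C^m$ norm by $C_m(1+j-i)^m\theta_0^{j-i}$. The argument for $y_i$ is the same.

The inverse of $\psi_{j,i}$ is $q\mapsto(x(F^{j-i}q),\,y(F^{-i}q))$. Its bounds follow by the chain rule from $\|DF^{\pm1}\|<\Theta$ on $\mathbb B$.

Finally, write $DF(x_i,y_i)=\begin{pmatrix}a_i&b_i\\c_i&d_i\end{pmatrix}$. Then $\partial_Xy_i=\sigma_i\,\partial_Xx_i$, where
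$$\sigma_0=0,\qquad\sigma_{i+1}=(c_i+d_i\sigma_i)(a_i+b_i\sigma_i)^{-1}.$$
For small $\delta$ this recursion uniformly contracts the unit ball of matrices, so the $\sigma_i$ are uniformly bounded in every $C^m$. Since $\partial_Xx_j=I$,
$$|\det\partial_Xx_0|^{-1}=\prod_{i<j}|\det(a_i+b_i\sigma_i)|.$$
Each factor has bounded derivatives, and tends uniformly to $J$ as $\delta\to0$. The function $\omega_j$ is $|\det\partial_Xx_0|$ times the density of $\mathrm{vol}$ at $\psi_{j,0}$. This gives the last two bounds. ∎

For $t\in(\theta\delta,\delta)$ define the open fundamental annuli
$$I_t=\{|x|<t\}\setminus F^{-1}\{|x|\le t\}\subset W^u,\qquad I'_t=\{|y|<t\}\setminus F\{|y|\le t\}\subset W^s.$$

**Observation 4.** *Let $\mathcal V$ be a finite-dimensional space of scalar or vector distributions on the punctured open disc $\mathrm{int}\,W^u\setminus\{p\}$. Suppose that each has support invariant under the local dynamics. Then, for all but finitely many $t$, no nonzero element of $\mathcal V$ vanishes on $I_t$. The same holds for $W^s$ and $I'_t$.*

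Indeed, an element vanishing on $I_t$ is supported on the orbit of the sphere $|x|=t$. These orbits are disjoint for distinct $t\in(\theta\delta,\delta)$. Nonzero distributions with disjoint supports are linearly independent.

## 4. The spectrum can be observed from the fixed point

For $f\in\mathcal B$, let $\partial f$ denote its restriction to $\mathrm{int}\,W^s\setminus\{p\}$ in the general case. In the conservative case, let $\partial f$ denote the differential of that restriction.

**Lemma 5.** (a) *Let $0<|z|\le R'$. Suppose that $f\in\mathcal H$ satisfies $(I-zL)f=\alpha$, where $\alpha$ is a measure on $W^u$ with density in $C_c^\infty(I_t)$. Then the support of $\partial f$ is invariant under the local dynamics. If $\partial f=0$, then $f=0$.*

(b) *Suppose that $g\in\mathcal B'$ satisfies $g\circ F=\lambda g$ with $\lambda\ne0$. If the restriction of $g$ to $\mathrm{int}\,W^u\setminus\{p\}$ is locally constant, then $g$ is constant.*

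*Proof.* (a) In $\mathcal D'$ we have
$$f=z^{-n}L^{-n}f-\sum_{i=1}^nz^{-i}L^{-i}\alpha.\tag{5}$$
The sum is supported in $W^u$, so the elements $f$ and $z^nL^nf$ of $\mathcal B$ agree off $F^nW^u$. By Lemma 1(a), the identity $f=z^{-n}L^{-n}f$ therefore holds on stable plaques disjoint from $W^u$. This proves the invariance of the support.

Suppose that $\partial f=0$. Let $\mathcal W_0$ be a component of $\mathrm{int}\,W^s\setminus\{p\}$. On it $f$ equals a constant $c$, and $c=0$ in the general case. As $F^2\mathcal W_0\subset\mathcal W_0$, we have $c=z^{-2}c$.

It follows that $f$ restricts to $c$ on $\mathcal W\setminus W^u$, where $\mathcal W=\bigcup_nF^{-2n}\mathcal W_0$. By (F3), $\mathcal W$ is dense. Lemma 1(b) gives $f=c$ on $M\setminus W^u$. The equation for $f$ then gives $(1-z)c=0$. Hence $f_1=f-c$ solves the same equation and is supported in $W^u$.

Apply (5) to $f_1$. The support of $L^{-n}f_1$ shrinks to $p$, so
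$$f_1=-\sum_{i\ge1}z^{-i}L^{-i}\alpha\qquad\text{on }M\setminus\{p\}.$$
The measures $L^{-i}\alpha$ have total variation $\|\alpha\|$. They are supported in the disjoint annuli $F^{-i}I_t\subset\{|x|\le\delta\theta^i\}$.

By Lemma 1(c), the projection of $f_1\,\mathrm{vol}$ to the $x$-axis has a $C^{s-d}$ density. This density vanishes near each sphere $F^{-i}\{|x|=t\}$. So its derivatives of order at most $s-d$ vanish at $0$, and it is $O(|x|^{s-d})$. Integrating its modulus over $F^{-i}I_t$ gives
$$|z|^{-i}\|\alpha\|=O(\theta^{i(s-d)}).$$
By (4), $\alpha=0$. Thus $f_1$ is supported at $p$, and it vanishes by Lemma 1(c). So $f$ is constant. Since $f\in\mathcal H$, it is zero.

(b) The equation propagates the constant value on one component of $\mathrm{int}\,W^u\setminus\{p\}$ to the corresponding component of the punctured global unstable leaf. That component is dense, so Lemma 1(b) applies. ∎

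For a real vector field $a\in C_c^\infty(I_t)$ and a real function $b\in C_c^\infty(I'_{t'})$, define
$$\langle u_a,g\rangle=\int a(x)\cdot\nabla_xg(x,0)\,dx,\qquad v_b(f)=\int f(0,y)\,b(y)\,dy.$$
In the conservative case we require $b=\operatorname{div}\beta$ for a real vector field $\beta\in C^\infty_c(I'_{t'})$. In the general case $b$ is arbitrary and we put $\beta=0$. By Lemma 1(a), $u_a\in\mathcal H$ and $v_b$ is bounded on $\mathcal B$. Finite families $a_1,\dots,a_k$ and $b_1,\dots,b_l$ therefore define real operators
$$u:\mathbb C^k\to\mathcal H,\qquad v:\mathcal H\to\mathbb C^l.$$

**Lemma 6.** *One can choose $t,t'$, such families with $k$ arbitrarily large, and a real bounded operator $\kappa:\mathcal H\to\mathbb C^k$, so that:*

- *$L_1=L-u\kappa$ has spectral radius less than $1/R'$ on $\mathcal H$;*
- *$B_0(z)=v(I-zL_1)^{-1}u$ is injective for $0<|z|\le R'$.*

*Proof.* Let $\Pi$ be the real finite-rank spectral projector of $L|_{\mathcal H}$ for the eigenvalues of modulus at least $1/R'$. A left eigenvector for one of these eigenvalues extends to a non-constant $g\in\mathcal B'$ with $g\circ F=\lambda g$. By Lemma 5(b), the differential of its restriction to the punctured unstable disc is nonzero.

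Apply Observation 4 to these differentials, one eigenspace at a time. We obtain $t$ and $a_1,\dots,a_k$ such that no such left eigenvector annihilates the range of $u$. By discarding and adding vector fields, we make $u$ injective and $k$ as large as required.

We now use the Hautus test and the pole-shifting theorem [So]: if $(\mathsf L,\mathsf u)$ is a pair of real matrices and no left eigenvector of $\mathsf L$ annihilates $\mathsf u$, then $\mathsf L-\mathsf u\kappa_0$ is nilpotent for some real $\kappa_0$. Apply this to $(L|_{\operatorname{ran}\Pi},\Pi u)$ and set $\kappa=\kappa_0\Pi$. Then $L_1=L$ on $\ker\Pi$, and $L_1$ is nilpotent on $\mathcal H/\ker\Pi$. This proves the first property.

For $0<|z|\le R'$, every $f$ in the $k$-dimensional space $(I-zL_1)^{-1}u(\mathbb C^k)$ satisfies $(I-zL)f\in\operatorname{ran}u$. By Lemma 5(a) and Observation 4, for all but finitely many $t'$ (depending on $z$), finitely many functionals $v_b$ separate this space.

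Choose such a $t'$ and such functionals for $z=1$. By analyticity, $B_0(z)$ is then injective outside a finite subset of $\mathbb D_{R'}$. Move $t'$ slightly, keeping the existing supports inside $I'_{t'}$, so that it is suitable for each nonzero exceptional $z$. Adding finitely many functionals removes those exceptions. ∎

Fix these choices, with $k$ at least the length of every list $\Sigma(\lambda)$ with $|\lambda|\ge1/R$. Let $I\subset I_t$ and $I'\subset I'_{t'}$ be compact sets containing the supports of all the $a$'s and of all the $b$'s and $\beta$'s, respectively.

## 5. The perturbation

Fix a constant $C_*$, to be specified in Section 6. Consider real $k\times l$ matrix polynomials
$$\Phi(z)=\sum_{j=N}^{N'}\Phi_jz^j,\qquad\sup_{\mathbb D_\rho}|\Phi|\le C_*.\tag{6}$$
Cauchy's estimate gives $|\Phi_j|\le C_*\rho^{-j}$. Throughout this section $N$ is large. Constants may depend on $C_*$, but **not on $N$, $N'$ or $\Phi$**.

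On $\mathbb B$ define the vector field
$$Z_j=\sum_{i,i'}(\Phi_j)_{ii'}\Big(b_{i'}(Y)\,a_i(X)\cdot\partial_X-\operatorname{div}a_i(X)\,\beta_{i'}(Y)\cdot\partial_Y\Big).$$
Let $h_j^t$ be the flow of $Z_j/\omega_j$. Put $n_j=\lfloor j/2\rfloor$ and $m_j=j-n_j$, and let
$$H_j=\psi_{j,n_j}\circ h_j^1\circ\psi_{j,n_j}^{-1},$$
extended by the identity. This diffeomorphism is supported in $Q_j=\psi_{j,n_j}(I\times I')$.

In the conservative case $\operatorname{div}Z_j=0$, so $h^t_j$ preserves $\omega_j\,dX\,dY=\psi_{j,n_j}^*\mathrm{vol}$. Thus $H_j$ preserves volume.

For $i,j\ge N$ we claim that
$$F^nQ_j\cap Q_i=\varnothing\quad\text{for }0\le n\le m_j+n_i,\quad\text{unless }n=0\text{ and }i=j.\tag{7}$$
To see this, take $(X,Y)\in I\times I'$. Its orbit segment lies in the box $\{|x|<t,\ |y|<t'\}$. The next point of the orbit is close to $F(X,0)$, and the preceding point is close to $F^{-1}(0,Y)$. For large $N$, both are outside the box. So the segment is a maximal visit to the box.

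If $q\in Q_j$ and $F^nq\in Q_i$, then $[-n_j,m_j]$ and $[n-n_i,n+m_i]$ are the time intervals of two maximal visits of one orbit. They are therefore equal or disjoint. This proves (7).

Let $H$ be the product of the $H_j$, which have disjoint supports, and define
$$G_\Phi=F\circ H.$$
By Lemma 3, the vector field generating $H_j$ has $C^r$ norm at most
$$C\big(\rho^{-1}J_0\,\theta^{1/2}\Theta^{r/2}\big)^j.$$
By (3), $G_\Phi\to F$ in $C^r$ as $N\to\infty$, uniformly in $N'$ and $\Phi$. The support of $H$ excludes $p$ and shrinks to $p$. In particular, $G_\Phi\in\mathscr A$ for large $N$, by structural stability.

### An exact identity

Set $D_j=L_{H_j}-I$ and $K_j=L^{m_j}D_jL^{n_j}$. Both take values in functions of mean zero.

**Lemma 7.** *There are operator polynomials $U(z)$ and $V(z)$ on $C^\infty$ and $\mathcal D'$, with polynomial inverses and preserving the mean, such that*
$$V(z)\,(I-zL_{G_\Phi})\,U(z)=I-zL-\sum_jz^jK_j.$$

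*Proof.* Put $T=zL$. By (7), $I-zL_{G_\Phi}=I-T-T\sum_jD_j$, and
$$D_iT^nD_j=0\qquad(1\le n\le m_j+n_i).\tag{8}$$
Define
$$U=I+\sum_j\sum_{n=1}^{m_j-1}T^nD_j,\qquad V=I+\sum_j\sum_{n=0}^{n_j-1}T^{m_j}D_jT^n.$$
By (8), $(U-I)^2=(V-I)^2=0$. Telescoping, and using (8) to remove the cross terms, gives
$$\Big(I-T-T\sum_jD_j\Big)U=I-T-\sum_jT^{m_j}D_j,$$
$$V\Big(I-T-\sum_jT^{m_j}D_j\Big)=I-T-\sum_jT^{m_j}D_jT^{n_j}.\qquad∎$$

### The main estimate

**Lemma 8.** *We have $K_j=u\Phi_jv+S_j$, with $\|S_j\|_{\mathcal H\to\mathcal H}\le C\vartheta^j$. The operator $S_j$ is real and depends strongly continuously on $\Phi_j$.*

*Proof.* Put $\iota=\psi_{j,0}$, $o=\psi_{j,j}$, $\iota_0(X,Y)=(0,Y)$ and $o_0(X,Y)=(X,0)$. For smooth $f$ and $g$,
$$\begin{aligned}\mathfrak b(f,g):=\langle K_jf,g\rangle&=\int (f\circ\iota)\,(g\circ o\circ h_j^1-g\circ o)\,\omega_j\,dX\,dY\\&=\int_0^1\!\!\int (f\circ\iota)\,\big([Z_j(g\circ o)]\circ h_j^t\big)\,\frac{\omega_j}{\omega_j\circ h_j^t}\,dX\,dY\,dt,\end{aligned}$$
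whereas
$$\mathfrak b_0(f,g):=\langle u\Phi_jvf,g\rangle=\int (f\circ\iota_0)\,Z_j(g\circ o_0)\,dX\,dY.$$
Both forms depend only on the values of $f$ and $g$ on $\mathbb B$. By (2), it suffices to prove, for test functions on $\mathbb R^d$, that
$$|(\mathfrak b-\mathfrak b_0)(f,g)|\le C\vartheta^j\,\|w\hat f\|_2\,\|w'\hat g\|_2.\tag{9}$$

Put $\epsilon=\theta^j$ and $c=(J_1/\rho)^j$, so that $\rho^{-j}(\epsilon+c)\le2\vartheta^j$. By Lemma 3, $h_j^t-\mathrm{id}$ and $\omega_j/(\omega_j\circ h_j^t)-1$ are $O(c)$ in every $C^m$.

In particular, $\tilde H=\iota\circ h_j^1\circ\iota^{-1}$ has volume Jacobian close to $1$. Since $K_j=L^j(L_{\tilde H}-I)$, we obtain the crude bound
$$|\mathfrak b(f,g)|\le C\Gamma^j\|f\|_2\|g\|_2.\tag{10}$$

*Step 1: plane waves.* Let $\hat{\mathfrak b}$ and $\hat{\mathfrak b}_0$ be the values of the forms on plane waves with frequencies $\zeta=(\xi,\eta)$ and $\zeta'=(\xi',\eta')$. They have the form $\int e^{i\varphi}\,i\zeta'\cdot\mathfrak a$ and $\int e^{i\varphi_0}\,i\zeta'\cdot\mathfrak a_0$. The amplitudes are supported in $I\times I'$, and $\varphi_0=\eta\cdot Y+\xi'\cdot X$. In every $C^m$,
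$$\varphi-\varphi_0=O\big(\epsilon(|\xi|+|\eta'|)+c|\xi'|\big),\qquad\mathfrak a_0=O(\rho^{-j}),\qquad\mathfrak a-\mathfrak a_0=O(\vartheta^j).$$
Interpolate linearly between the two phases and between the two amplitudes, and differentiate in the interpolation parameter. This gives
$$|\hat{\mathfrak b}-\hat{\mathfrak b}_0|\le C\vartheta^j\langle\zeta\rangle^2\langle\zeta'\rangle^2.\tag{11}$$
Suppose, for a sufficiently large constant $C_0$, that
$$|\eta|+|\xi'|\ge C_0\,\epsilon\,(|\xi|+|\eta'|).\tag{12}$$
Then the interpolated phases have gradients of size at least $(|\eta|+|\xi'|)/4$, and higher derivatives of size $O(|\eta|+|\xi'|)$. Integration by parts improves (11) by a factor $C_m(1+|\eta|+|\xi'|)^{-m}$, for any $m$.

*Step 2: non-exceptional frequencies.* Let $\mathcal S_n=\{2^n\le\langle\zeta\rangle<2^{n+1}\}$. For a large constant $C_1$, let $\mathcal E$ be the union of the product sets
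$$(\mathcal S_n\cap\mathcal C)\times(\mathcal S_{n'}\setminus\mathcal C')\quad\text{with }2^{n'}\le C_1\epsilon2^n,$$
$$(\mathcal S_n\setminus\mathcal C)\times(\mathcal S_{n'}\cap\mathcal C')\quad\text{with }2^{n}\le C_1\epsilon2^{n'}.$$
We claim that outside $\mathcal E$,
$$|\hat{\mathfrak b}-\hat{\mathfrak b}_0|\le C\vartheta^j\,w(\zeta)\,w'(\zeta')\,(\langle\zeta\rangle\langle\zeta'\rangle)^{2-s}.\tag{13}$$

- If $\zeta\in\mathcal C$ and $\zeta'\in\mathcal C'$, this is (11).
- If $\zeta\notin\mathcal C$ and $\zeta'\notin\mathcal C'$, then $|\eta|\asymp|\zeta|$ and $|\xi'|\asymp|\zeta'|$. So (12) holds, and integration by parts gives (13).
- If $\zeta\in\mathcal C$ and $\zeta'\notin\mathcal C'$, we need to improve (11) by $\langle\zeta'\rangle^{-2s}$. We may assume that $|\zeta'|\ge1$. Then $|\xi'|\asymp\langle\zeta'\rangle\ge C_1\epsilon\langle\zeta\rangle/2$. So (12) holds for $C_1$ and $N$ large, and gives the improvement.
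- The remaining case is symmetric.

Since $\langle\zeta\rangle^{2-s}\in L^2$, the Cauchy–Schwarz inequality shows that the frequencies outside $\mathcal E$ contribute at most the right side of (9).

*Step 3: exceptional frequencies.* Here we estimate the two forms separately. By (10), a product set with indices $n,n'$ contributes to $\mathfrak b$ at most
$$C\Gamma^j\,2^{-s|n-n'|}\,\|w\hat f\|_{L^2(\mathcal S_n)}\|w'\hat g\|_{L^2(\mathcal S_{n'})}.$$
On $\mathcal E$ we have $2^{-|n-n'|}\le C_1\epsilon$. By Young's inequality, the sum is at most $C\Gamma^j\epsilon^s\|w\hat f\|_2\|w'\hat g\|_2$. By (4), $\Gamma^j\epsilon^s\le\vartheta^j$.

The function $\rho^j\hat{\mathfrak b}_0$ decreases rapidly in $(\eta,\xi')$, uniformly in $j$. Hence
$$|\hat{\mathfrak b}_0|\le C\rho^{-j}\,w(\zeta)\,w'(\zeta')\,(\langle\zeta\rangle\langle\zeta'\rangle)^{-s}.$$
On $\mathcal E$ we have $(\langle\zeta\rangle\langle\zeta'\rangle)^{-1}\le C_1\epsilon$. So there $\hat{\mathfrak b}_0$ itself satisfies the bound in (13). This proves (9).

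For smooth $f$, the function $K_jf$ depends continuously on $\Phi_j$ in $C^\infty$. Strong continuity follows from density and the uniform bound. ∎

### Reduction to a matrix

Put $S_\Phi(z)=\sum_jz^jS_j$. By Lemma 8 and (3),
$$\sup_{\mathbb D_{R'}}\|S_\Phi\|\le C(R'\vartheta)^N\longrightarrow0\qquad(N\to\infty).$$
This holds even though $\Phi$ itself may be very large on $\mathbb D_{R'}$.

For large $N$, the operator $P_\Phi=I-zL_1-S_\Phi$ is therefore invertible on $\mathcal H$ for all $z\in\mathbb D_{R'}$. Define the real holomorphic matrices
$$A_\Phi=I_k-z\kappa P_\Phi^{-1}u,\qquad B_\Phi=vP_\Phi^{-1}u.$$
For $\Phi=0$ we have $S_\Phi=0$, and we recover the matrix $B_0$ of Lemma 6.

**Lemma 9.** (a) *The differences $A_\Phi-A_0$ and $B_\Phi-B_0$ are divisible by $z^N$. They tend to $0$ on $\mathbb D_{R'}$ as $N\to\infty$, uniformly in $z$, $N'$ and $\Phi$.*

(b) *For fixed $N$ and $N'$, both matrices depend continuously on $\Phi$, locally uniformly in $|z|<R'$.*

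(c) *For $1<|z_0|\le R'$, the list $\mathrm{Sp}(G_\Phi)(1/z_0)$ is the pole type of $(A_\Phi-\Phi B_\Phi)^{-1}$ at $z_0$. This matrix has no poles in $\mathbb D_1$.*

*Proof.* Part (a) follows from the Neumann series. The same series and strong continuity give continuity in $\Phi$ for each $z$. Uniform boundedness then gives (b).

For (c), Lemmas 7 and 8 show that, on smooth functions of mean zero,
$$(I-zL_{G_\Phi})^{-1}=U\,\big(P_\Phi-u(z\kappa+\Phi v)\big)^{-1}\,V.$$
This holds first as an identity of power series, and then by meromorphic continuation.

Put $\mathsf X=P_\Phi^{-1}u$ and $\mathsf Y=z\kappa+\Phi v$. The operator being inverted is $P_\Phi(I-\mathsf X\mathsf Y)$. Both $(I-\mathsf X\mathsf Y)\oplus I$ and $I\oplus(I-\mathsf Y\mathsf X)$ are obtained from $\begin{pmatrix}I&\mathsf X\\\mathsf Y&I\end{pmatrix}$ by invertible holomorphic row and column operations. So their inverses have the same pole types. Finally, $I-\mathsf Y\mathsf X=A_\Phi-\Phi B_\Phi$. ∎

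## 6. Proof of Proposition 2

It remains to choose $\Phi$.

**Step 1: the target matrix.** The real functions holomorphic near $\mathbb D_{R'}$ form a principal ideal domain, since every nonzero element is a real polynomial times a unit. We use Smith normal form over this ring.

The matrix $B_0$ is injective away from $0$. Hence there are an integer $\nu\ge1$ and a real holomorphic matrix $B^+$ such that
$$B^+B_0=z^\nu I_k.$$
Also $A_0=O_1\,\mathrm{diag}(\pi_1^0,\dots,\pi_k^0)\,O_2$, where $O_1$ and $O_2$ are invertible and $\pi^0_{i+1}$ divides $\pi_i^0$.

Let $\pi_i$ be the real monic polynomial whose zeros lie in $\{1<|z|\le R\}$, and whose order at each such $z$ is the $i$-th entry of $\Sigma(1/z)$. A missing entry is read as $0$. Put
$$\pi=\prod_i\pi_i,\qquad E=\mathrm{diag}(\pi_1,\dots,\pi_k)\,O_2,\qquad\Omega=A_0E^{-1}=O_1\,\mathrm{diag}(\pi_i^0/\pi_i).$$
By Lemma 9(c) for $\Phi=0$ and the hypothesis on $\Sigma$, the matrix $\Omega$ is holomorphic and invertible near $\mathbb D_\rho$.

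Let $\Xi_N$ be the Taylor polynomial of degree $N+\nu$ of $\Omega'\Omega^{-1}$. Define $\Omega_N$ by
$$\Omega_N'=\Xi_N\Omega_N,\qquad\Omega_N(0)=\Omega(0).$$
Then $\Omega_N$ is real, entire and everywhere invertible, and $\Omega_N\equiv\Omega \pmod{z^{N+\nu}}$. Moreover $\Omega_N\to\Omega$ uniformly on $\mathbb D_\rho$. We can therefore fix $C_*$ with
$$C_*>4\sup_N\ \sup_{\mathbb D_\rho}\ \big(|A_0|+1+2|\Omega_NE|\big)\,|B^+|.\tag{14}$$
This choice involves only the unperturbed data and $\Sigma$.

**Step 2: a holomorphic solution.** Let $\mathcal K$ be the compact convex set of polynomials satisfying (6). For $\Phi\in\mathcal K$, let $\Delta_\Phi$ be the Taylor polynomial of degree $N+\nu-1$ of $(A_\Phi-A_0)A_0^{-1}$.

This polynomial has at most $\nu$ terms, and involves only the first $\nu$ Taylor coefficients of $A_0^{-1}$. Cauchy's estimates give
$$\sup_{\mathbb D_{R'}}|\Delta_\Phi|\le C\sup_{\mathbb D_{R'}}|A_\Phi-A_0|,$$
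with $C$ independent of $N$. Using Lemma 9(a), fix $N\ge\nu$ so large that Section 5 applies, that $G_\Phi$ is as close to $F$ as required, and that on $\mathbb D_{R'}$
$$|A_\Phi-A_0|\le1,\qquad|\Delta_\Phi|\le\tfrac12,\qquad|z^{-\nu}B^+B_\Phi-I|\le\tfrac12.$$
These bounds hold for all $N'$ and all $\Phi\in\mathcal K$. Define
$$E_\Phi=(I+\Delta_\Phi)\,\Omega_NE,\qquad\Phi^*=z^{-\nu}(A_\Phi-E_\Phi)\,(z^{-\nu}B^+B_\Phi)^{-1}B^+.$$
By construction, $E_\Phi\equiv A_\Phi\pmod{z^{N+\nu}}$. So $\Phi^*$ is real, holomorphic on $\mathbb D_{R'}$, and divisible by $z^N$. It satisfies
$$A_\Phi-\Phi^*B_\Phi=E_\Phi.\tag{15}$$
By (14) and the maximum principle, $|\Phi^*|\le C_*/2$ on $\mathbb D_\rho$. On $\mathbb D_{R'}$, the holomorphic matrices $\Phi^*$ and $\pi E_\Phi^{-1}$ have bounds that depend on $N$, but not on $N'$ or $\Phi$.

**Step 3: truncation without moving the zeros.** Divide by $\pi$ to write
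$$\Phi^*=z^N(\Psi_0+\pi\Psi),$$
where $\Psi_0$ is a polynomial of degree less than $\deg\pi$. The zeros of $\pi$ lie in the interior of $\mathbb D_{R'}$. So $\Psi$ is bounded on $\mathbb D_{R'}$, independently of $N'$ and $\Phi$.

Let $\Psi_1$ be the Taylor polynomial of $\Psi$ of degree $N'-N-\deg\pi$, and put
$$\mathcal T\Phi=z^N(\Psi_0+\pi\Psi_1).$$
As $N'\to\infty$, we have $\Psi-\Psi_1\to0$ on $\mathbb D_R$, uniformly in $\Phi$. From (15),
$$A_\Phi-(\mathcal T\Phi)B_\Phi=\Big[I+z^N(\Psi-\Psi_1)\,B_\Phi\,\pi E_\Phi^{-1}\Big]E_\Phi.\tag{16}$$
Fix $N'$ so large that $\mathcal T(\mathcal K)\subset\mathcal K$ and the bracket is invertible on $\mathbb D_R$ for all $\Phi\in\mathcal K$.

**Step 4: the fixed point.** By Lemma 9(b), $\mathcal T$ is continuous. Brouwer's theorem gives $\Phi\in\mathcal K$ with $\mathcal T\Phi=\Phi$. By (16), the matrix $(A_\Phi-\Phi B_\Phi)^{-1}$ has the same pole types on $\mathbb D_R$ as $\mathrm{diag}(\pi_i)^{-1}$. Lemma 9(c) shows that $G=G_\Phi$ satisfies (i).

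For (ii), keep $C_*$ and $N$ fixed, and replace the $\pi_i$ by nearby real monic polynomials of the same degrees. The definition of $\Omega_N$ uses only finitely many Taylor coefficients of $\Omega$ at $0$. So it still makes sense, and it depends continuously on the $\pi_i$.

Thus the strict inequality (14) persists for this one value of $N$. Steps 2–4 use nothing more, and apply unchanged. Choose the new polynomials so that their product has only simple zeros. This proves (ii). ∎

## 7. Proofs of the main results

### Theorem B

Both spectra are discrete, so they agree on $\{|\lambda|\ge1/\rho\}$ for some $\rho>1/\tau_r$. Proposition 2 does not change $D_pF$. We can therefore apply it repeatedly with a fixed ratio $R/\rho>1$. Finitely many applications give the following statement.

> $(*)$ If $\mathrm{Sp}(F)=\Sigma$ on $\{|\lambda|\ge\tau_r\}$, then for each $\tau>0$ there are maps $G\in\mathscr A$, arbitrarily $C^r$-close to $F$, with $\mathrm{Sp}(G)=\Sigma$ on $\{|\lambda|\ge\tau\}$. They agree with $F$ near $p$ and outside a prescribed neighbourhood of $p$.

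Take integers $r=r_0<r_1<\cdots$ with $r_n\ge r(1/n)$ for $n\ge1$, where $r(\cdot)$ comes from (F2). Put $F_0=F$. Let $\mathcal N_0\subset\mathcal U$ be a small closed $C^r$-ball about $F$, consisting of transitive Anosov diffeomorphisms.

Inductively, apply $(*)$ to $F_{n-1}$ with regularity $r_{n-1}$. This gives $F_n$ in the interior of $\mathcal N_{n-1}$ such that
$$\mathrm{Sp}(F_n)=\Sigma\quad\text{on }\{|\lambda|\ge\min(\tau_{r_n},1/n)\}.$$
Choose a closed $C^{r_n}$-ball $\mathcal N_n\subset\mathcal N_{n-1}$ about $F_n$, of radius at most $2^{-n}$. By (F2), we can take it so small that the following holds. If $G\in\mathcal N_n$ shares with $F_n$ a resonance $\lambda$ of modulus greater than $1/n$, with the same multiplicity, then
$$\operatorname{rank}(L_G-\lambda)^i\Pi_\lambda^G\ \ge\ \operatorname{rank}(L_{F_n}-\lambda)^i\Pi_\lambda^{F_n}\qquad\text{for all }i.\tag{17}$$

The sequence $F_n$ converges in $C^\infty$ to a map $G\in\mathscr A$ that lies in every $\mathcal N_n$. By (F2), $G$ has exactly the resonances and multiplicities of $\Sigma$. By (17), the ranks for $G$ are at least those prescribed by $\Sigma$. Lower semicontinuity at $G$ gives the reverse inequalities. Hence the Jordan blocks agree too. ∎

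### Theorem A

By Theorem B with $r=1$, it suffices to find an area-preserving Anosov map in the given homotopy class for which $\tau_1=1/J$ is close to $1$, and which has no resonance in $\{\tau_1\le|\lambda|<1\}$.

By the classical theory of periodic continued fractions (see also [SBJ2]), $\mathsf A$ is conjugate in $GL_2(\mathbb Z)$ to
$$\pm\prod_{i=1}^\ell\begin{pmatrix}k_i&1\\1&0\end{pmatrix},\qquad\ell\ge1,\quad k_i\ge1.$$
We may assume that it has this form. View $\mathbb T^2$ as $\{|z|=|w|=1\}$. For $t>0$ put $c_i=e^{-2t/k_i}$ and
$$T_i(z,w)=\Big(\Big(\frac{z+c_i}{1+c_iz}\Big)^{k_i}w,\ z\Big).$$
Let $F=T_1\circ\cdots\circ T_\ell$. If the sign is negative, compose it with the inversion $(z,w)\mapsto(\bar z,\bar w)$, which commutes with each $T_i$. Then $F$ is homotopic to $\mathsf A$.

In angular coordinates, $DT_i=\begin{pmatrix}g_i&1\\1&0\end{pmatrix}$ with $g_i>0$. So $F$ preserves area, and $D(F^2)$ has strictly positive entries and determinant $1$. By the cone criterion, $F$ is Anosov.

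At the fixed point $p=(1,1)$ we have $g_i=k_i\tanh(t/k_i)<t$. Hence $\|D_pT_i\|=e^{\operatorname{arsinh}(g_i/2)}<e^{t/2}$, and
$$\tau_1=1/J>e^{-\ell t/2}.\tag{18}$$

To bound the resonances we use the degree function of [PS]. Give $e_{m,n}=z^mw^n$ the degree $|m|+|n|$ if $mn\ge0$, and the degree $-|m|-|n|$ otherwise. Taylor expansion gives
$$e_{m,n}\circ T_i=e^{-2t|m|}e_{n,m}+\sum_{h\ge1}\alpha_h\,e_{n+h\operatorname{sgn}m,\,m},$$
where the sum is absent if $m=0$. The first term has the same degree as $e_{m,n}$. All the other terms have strictly larger degree.

Thus composition with $T_i$ is block triangular on $L^2$. Its diagonal blocks are finite-dimensional, and are given by $\Delta e_{m,n}=e^{-2t|m|}e_{n,m}$, independently of $i$. In degree $\nu$ we have $\Delta^2=e^{-2t|\nu|}I$. The inversion preserves degree and commutes with $\Delta$. So the diagonal block of composition with $F$ in degree $\nu$ has eigenvalues of modulus $e^{-\ell t|\nu|}$. Degree $0$ consists of the constants.

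A correlation between two characters involves only the finitely many degrees between theirs. Its generating function is therefore rational, with poles among the inverses of these eigenvalues. Trigonometric polynomials are dense in $C^\infty$, so such correlations detect every resonance. Hence all resonances other than $1$ have modulus at most $e^{-\ell t}$, which is less than $\tau_1$ by (18).

Choose $t$ so small that $\Sigma$ is empty on $\{|\lambda|\ge e^{-\ell t/2}\}$. Then $\Sigma$ and $\mathrm{Sp}(F)$ are both empty on $\{|\lambda|\ge\tau_1\}$, and Theorem B applies. ∎

### Corollary C

The space $\mathscr A$ is a Baire space. A subset is dense if it is $C^r$-dense for every $r$.

For (1), apply Theorem B to the spectrum obtained by deleting all resonances of modulus less than $\tau_r$.

For (2), let $\mathscr O_n$ be the set of maps with $N_F(\tau)>nN_0(\tau)$ for some $\tau<1/n$. It is open by (F2). To prove density, fix $F$ and $r$, and choose $\tau<\min(1/n,\tau_r)$. Theorem B lets us insert more than $nN_0(\tau)$ resonances in the interval $(\tau,\tau_r)$. Every map in $\bigcap_n\mathscr O_n$ has the stated property.

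For (3), the set of maps whose resonances of modulus at least $1/n$ are all simple is open by (F2). It is dense by Proposition 2(ii), applied with $\Sigma=\mathrm{Sp}(F)$ and $\rho$ large. Intersect over $n$. ∎

### Corollary D

By Theorem A there is an area-preserving Anosov map $G$, homotopic to the cat map, whose only resonances are the simple resonances
$$1,\qquad-\tfrac23,\qquad-\tfrac34.$$
Consider its suspension flow with roof $1$. The zeros of the dynamical determinant
$$d_G(z)=\exp\Big(-\sum_{n\ge1}\frac{z^n}n\sum_{G^nx=x}\frac1{|\det(I-D_xG^n)|}\Big)$$
are the inverses of the resonances of $G$, with multiplicity [BT]. The corresponding determinant of the flow is $d_G(e^{i\mu})$, and its zeros are the resonances of the flow, with multiplicity [DZ].

The flow resonances are thus the numbers $\mu$ with $e^{-i\mu}\in\{1,-\frac23,-\frac34\}$. By Poisson summation, the left side of (1) equals
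$$\sum_{n\ge1}\Big(1+\big(-\tfrac23\big)^n+\big(-\tfrac34\big)^n\Big)\,\delta(t-n).$$
Its mass at $t=1$ is $-5/12$. The right side of (1) is a positive measure, so (1) fails. ∎
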